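# On the Nonzero Digits of Linear Recurrence Sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\{u_n\}$ be a non-degenerate linear recurrence sequence of integers, and let $b\ge2$. The question studied here is how many nonzero digits $u_n$ has in base $b$. If some characteristic root is multiplicatively independent of $b$, then only $O_\varepsilon(sN^\varepsilon)$ of the first $N$ terms have at most $s$ nonzero digits, uniformly in the initial values. So $u_n$ has $n^{1+o(1)}$ nonzero digits for almost all $n$, whereas the published lower bounds are at most logarithmic. No dominant root is needed, and the result applies to the Fibonacci numbers in every base. The condition on the roots also characterizes the sequences whose expansions are far from periodic.

## 1. INTRODUCTION

Fix an integer $b\ge2$. Let $u=\{u_n\}_{n\ge0}$ be a sequence of integers, not identically zero, which satisfies
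$$u_{n+k}=c_1u_{n+k-1}+\dots+c_ku_n,\qquad c_i\in\mathbb Z,\quad c_k\ne0 .$$
Write $\sigma$ for the shift. The *minimal polynomial* of $u$ is the monic $f\in\mathbb Q[X]$ of least degree with $f(\sigma)u=0$. It has integer coefficients, and $f(0)\neq0$. Its degree $d$ is the *order* of $u$, and its zeros are the *roots* of $u$. We call $u$ (or $f$) *non-degenerate* if no quotient of two distinct roots is a root of unity. A root $\alpha$ is *independent of $b$* if no positive power of $\alpha$ is an integer power of $b$.

For an integer $x$, let $a_i(x)$, $i\geq 0$, be the digits of $|x|$ in base $b$. We measure the expansion of $x$ in three ways.

- The *digit sum* is $S(x)=\sum_i a_i(x)$.
- The *weight* $w(x)$ is the least number of nonzero terms in a representation $x=\sum_{i\ge0}e_ib^i$ with integers $|e_i|<b$.
- For $h\ge1$, the number of *breaks of period $h$* is $v_h(x)=\#\{i\ge0:a_i(x)\ne a_{i+h}(x)\}$.

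Clearly
$$w(u_n)\le\#\{i:a_i(u_n)\ne0\}\le S(u_n)=O(n).$$
For sequences such as the Fibonacci numbers one expects digits that look random, so that all three quantities have order $n$. We shall show that they are $n^{1+o(1)}$ for *almost all* $n$, that is, outside a set of density zero. This determines the exponent of growth. It falls short of a linear lower bound, and it gives no new bound valid for every $n$.

Weight and periodicity are related as follows. Here $\|z\|$ is the distance from $z$ to the nearest integer.

**Proposition 1.1.** *Let $x\in\mathbb Z$, $h\ge1$ and $k\ge0$.*

1. *$w((b^h-1)x)\le v_h(x)+h$.*
2. *If $b^k(b^h-1)x$ is a sum of $m$ terms of the form $\pm b^e$, then $v_h(x)\le Cm$, where $C$ depends only on $b$ and $h$.*

*Proof.* We may take $x\ge0$. Then (1) follows from
$$(b^h-1)x=\sum_{i\ge0}(a_i-a_{i+h})b^{i+h}-\sum_{i<h}a_ib^i .$$

For (2), we claim that there is $\theta_0>0$ such that $z$ and $b^hz$ have the same first digit after the point whenever $z\ge0$ and $\|(b^h-1)z\|<\theta_0$. Write $z=r+\theta$ with $(b^h-1)r\in\mathbb Z$ and $|\theta|<\theta_0$. Then $b^hz\equiv r+b^h\theta \pmod 1$. If $r$ is not an integer, it is not a multiple of $1/b$, and the claim holds for small $\theta_0$. If $r$ is an integer, it holds because $\theta$ and $b^h\theta$ are small and have the same sign.

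Taking $z=x/b^{i+h+1}$ for each break $i$ gives
$$\theta_0\,v_h(x)\le\sum_{p\in\mathbb Z}\|(b^h-1)x/b^p\|\le m\sum_{p\in\mathbb Z}\|b^{-p}\|\le m. \qquad\blacksquare$$

We use two deep results. The first is a consequence of the Subspace Theorem due to Evertse. The absolute values of a number field $K$ are normalized so that the product formula holds and
$$\operatorname{ht}(z_1:\dots:z_m)=\sum_v\log\max_i|z_i|_v$$
is the absolute logarithmic height. We put $\operatorname{ht}(z)=\operatorname{ht}(1:z)$, and write $\mathcal O$ for the ring of integers of $K$.

**Fact 1.2** [E, Theorem 1]. Let $\Sigma$ be a finite set of places of $K$ containing the infinite ones, and let $m\ge2$. Consider $\Sigma$-integers $z_1,\dots,z_m$ with sum zero, with no vanishing proper nonempty subsum, and with
$$\sum_{i=1}^m\sum_{v\in\Sigma}\log|z_i|_v\le\tfrac12\operatorname{ht}(z_1:\dots:z_m).$$
Only finitely many projective points $(z_1:\dots:z_m)$ arise in this way.

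**Corollary 1.3.** *Let $\Gamma\subset K^*$ be a finitely generated group, and let $M\ge2$. There is a constant $B$ with the following property. Suppose that $\sum_{i=1}^m\lambda_ig_i=0$, where $2\le m\le M$, $0\ne\lambda_i\in\mathcal O$, $g_i\in\Gamma$, and no proper nonempty subsum vanishes. Then, for all $i$ and $j$,*
$$\operatorname{ht}(g_i/g_j)\le3\sum_{k=1}^m\operatorname{ht}(\lambda_k)+B .$$

*Proof.* Choose $\Sigma$ so that $\Gamma$ consists of $\Sigma$-units, and put $z_i=\lambda_ig_i$. The product formula gives $\sum_{v\in\Sigma}\log|z_i|_v\le\operatorname{ht}(\lambda_i)$. So by Fact 1.2,
$$\operatorname{ht}(z_1:\dots:z_m)\le2\sum_k\operatorname{ht}(\lambda_k)+B.$$
For $i\ne j$, now use $\operatorname{ht}(g_i/g_j)\le\operatorname{ht}(z_i/z_j)+\operatorname{ht}(\lambda_i)+\operatorname{ht}(\lambda_j)$. $\blacksquare$

The second result is Schmidt's theorem on zero multiplicity.

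**Fact 1.4** [Sc]. The number of zeros of a non-degenerate linear recurrence sequence of complex numbers, not identically zero, is bounded in terms of its order alone.

**Corollary 1.5.** *Let $f$ be non-degenerate of degree $d$. There is $k_0\ge1$ such that every set of more than $k_0$ positive integers contains $n_1<\dots<n_d$ for which the powers $X^{n_i-n_1}$ form a basis of $\mathbb Q[X]/(f)$.*

*Proof.* Suppose that the powers $X^n$, with $n$ in the given set, do not span $\mathbb Q[X]/(f)$. Then some nonzero linear functional $\lambda$ vanishes on all of them. The sequence $\lambda(X^n)$ is nonzero and is annihilated by $f(\sigma)$, so Fact 1.4 bounds the size of the set. If the powers do span, select a basis from them and multiply it by the unit $X^{-n_1}$. $\blacksquare$

Our notation and standard facts about heights follow [BG].

## 2. DIGIT PROPERTIES

We consider three properties that the sequence $u$ may have.

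**(A)** For each $\varepsilon>0$ there is $C$ such that, for all positive integers $m$, $s$ and $N$,
$$\#\{1\le n\le N:w(mu_n)\le s\}\le CsN^\varepsilon .$$

**(B)** For each $h\ge1$ and $\varepsilon>0$, we have $v_h(u_n)\ge n^{1-\varepsilon}$ for almost all $n$.

**(C)** For each $h\ge1$, the sequence $v_h(u_n)/\log n$ is unbounded.

*Remarks.* 1. Proposition 1.1(1) shows that (A) implies (B). Obviously (B) implies (C).

2. The bound in (A) is best possible apart from the factor $N^\varepsilon$. Indeed, $w(u_n)\le s$ for all $n$ up to a constant multiple of $s$.

3. The sequence $(b^n-1)/(b-1)$ has many nonzero digits, but fails all three properties. The multiplier $m$ and the period $h$ serve to exclude such examples.

Senge and Straus [SS] proved that $S(a^n)\to\infty$ when the integer $a\geq2$ is independent of $b$. Stewart [St] used linear forms in logarithms to show that the number of nonzero digits is at least
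$$\frac{\log n}{\log\log n+C}-1 .$$
His bound holds for all large $n$, and it applies to recurrence sequences with a dominant root independent of $b$. Further recurrence sequences were treated by Luca [L], the Fibonacci and Lucas numbers by Bugeaud, Cipu and Mignotte [BCM], and digit changes by Blecksmith, Filaseta and Nicol [BFN]. Bounds of order $\log n$ are known for certain powers (see [R]) and, for almost all $n$, for various sequences of regular growth [CLRZ]. We know of no published bound of larger order for the Fibonacci numbers, even for almost all $n$.

Our main result is the following.

**Theorem 2.1.** *Let $f\in\mathbb Z[X]$ be monic and non-degenerate, with $f(0)\ne0$ and with a root independent of $b$. For each $\varepsilon>0$ there is $C=C(f,b,\varepsilon)$ such that every integer sequence $u$ with minimal polynomial $f$ satisfies*
$$\#\{1\le n\le N:w(u_n)\le s\}\le CsN^\varepsilon\qquad(s,N\ge1).$$

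The proof is given in Section 4. It is a familiar idea to treat blocks of digits as small coefficients in an application of the Subspace Theorem. Drmota and Spiegelhofer [DS] and Bugeaud [B] use that theorem to rule out long runs and repetitions in the binary expansion of $3^n$. We apply it inside short windows of the expansion, at every scale.

For order $d\ge2$ there is a further obstacle. A single term of small weight says little about its neighbours. We need $d$ such terms to recover the sequence, and solving for it introduces a denominator that depends on their positions. Division by this denominator turns runs of zeros into periodic strings. We therefore count the places where an expansion differs from that of every rational number of bounded denominator. This is done in Section 3.

## 3. POWERS OF AN ALGEBRAIC INTEGER

Throughout this section, $\alpha\neq0$ is an algebraic integer independent of $b$, and $K=\mathbb Q(\alpha)$. Fix a $\mathbb Z$-basis of $\mathcal O$, and let $|\cdot|$ be the corresponding maximum norm on $K\otimes\mathbb R$. Fix a positive integer $\kappa$ such that
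$$|\alpha z|\le b^\kappa|z|\qquad(z\in K\otimes\mathbb R).$$
Constants may depend on $\alpha$, $b$ and the basis. Any other dependence is indicated.

Let $\{z\}$ be the representative of $z$ modulo $\mathcal O$ whose coordinates lie in $[-\frac12,\frac12)$, and put $\|z\|=|\{z\}|$.

### [3.i] From vanishing sums to nonzero digits

For $x\in\mathcal O$ and $p\in\mathbb Z$, define the balanced digits of $x$ and their support by
$$\delta_p(x)=b\{x/b^{p+1}\}-\{x/b^p\}\in\mathcal O,\qquad D(x)=\{p:\delta_p(x)\ne0\}.$$
Telescoping gives
$$\sum_{p\le r<p+L}\delta_r(x)b^{r-p}=b^L\{x/b^{p+L}\}-\{x/b^p\}.\tag{1}$$

**Lemma 3.1.** *Let $x\in\mathcal O$.*

1. *If a finite set $A$ meets $D(x)$, then $\sum_{r\in A}\delta_r(x)b^r\ne0$.*
2. *If $D(x)$ misses $[p,p+L)$, then $\|x/b^{p+L}\|\le\frac12b^{-L}$.*
3. *If $\|x/b^{p+L}\|<\frac12b^{-L}$, then $D(x)$ misses $[p,p+L)$.*

*Proof.* The coordinates of $\delta_r(x)$ are integers of modulus less than $(b+1)/2$, hence at most $b-1$. So the highest nonzero term of the sum cannot be cancelled by the lower ones. This proves the first assertion. The second follows from equation (1).

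Under the hypothesis of the third, $b^L\{x/b^{p+L}\}$ is congruent to $x/b^p$ and has norm less than $\frac12$. Thus the right side of equation (1) vanishes, and the first assertion applies. $\blacksquare$

The independence of $\alpha$ enters only through the next estimate.

**Lemma 3.2.** *There is $c_0>0$ such that $\operatorname{ht}(\alpha^tb^m)\ge c_0|t|$ for all integers $t$ and $m$.*

*Proof.* By the product formula,
$$\operatorname{ht}(\alpha^tb^m)=\tfrac12\sum_v\big|\,t\log|\alpha|_v+m\log|b|_v\big| .$$
It suffices to show that the right side is a norm in $(t,m)\in\mathbb R^2$. Otherwise there is a real $\lambda$ with $\log|\alpha|_v=\lambda\log|b|_v$ for all $v$. A finite place dividing $b$ shows that $\lambda=j/k$ is rational, with $k\geq1$. Then $\alpha^kb^{-j}$ has height zero, so it is a root of unity by Kronecker's theorem. This contradicts independence. $\blacksquare$

Given a positive integer $\ell$, the *$\ell$-cells* are the intervals $I_j=[j\ell,(j+1)\ell)$, $j\in\mathbb Z$. For $A\subset\mathbb Z$ and an interval $J$ of indices, let $\chi_J(A)$ be the number of $j\in J$ for which $I_j$ meets $A$.

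**Proposition 3.3.** *There are a positive integer $\Lambda$ and a constant $c_1>0$ with the following property. For each $R\ge2$ there is $\ell_0(R)$ such that, if*
$$\ell\ge\ell_0(R),\qquad1\le t\le R,\qquad x\in\mathcal O,\qquad y=\alpha^{t\ell}x,$$
*and $D(y)$ meets $I_i$, then*
$$\chi_J(D(x))+\chi_J(D(y))\ge c_1t,\qquad\text{where } J=[i-\Lambda t,\,i+\Lambda t].$$

*Proof.* There is $C_0\geq0$ such that $\operatorname{ht}(\lambda)\le C_0+\log|\lambda|$ for every nonzero $\lambda\in\mathcal O$. Put $C_1=C_0+\kappa\log b$, and choose $\Lambda$ with $\Lambda\log b\ge8C_1$.

For $z\in\{x,y\}$, consider the blocks
$$\beta_j(z)=\sum_{r\in I_j}\delta_r(z)b^{r-j\ell}.$$
By equation (1), $|\beta_j(z)|\le b^\ell$. By Lemma 3.1, the number $k$ of nonzero blocks of $x$ and $y$ with $j\in J$ is exactly the quantity to be estimated.

Also put
$$E_r=\{y/b^r\}-\alpha^{t\ell}\{x/b^r\}.$$
Since $\alpha\mathcal O\subset\mathcal O$, we have $E_r\in\mathcal O$. Moreover $|E_r|\le b^{\kappa t\ell}$.

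Let $p=(i-\Lambda t)\ell$ and $p'=(i+\Lambda t+1)\ell$. Apply equation (1) to $x$ and $y$ on $[p,p')$ and subtract. This gives
$$\sum_{j\in J}\beta_j(y)b^{j\ell}-\sum_{j\in J}\beta_j(x)\alpha^{t\ell}b^{j\ell}+E_pb^p-E_{p'}b^{p'}=0.\tag{2}$$
Each term is an element of $\mathcal O$ times an element of the group $\Gamma$ generated by $\alpha$ and $b$. The nonzero blocks have height at most $C_1\ell$. The two boundary coefficients $E_p$ and $E_{p'}$, when nonzero, have height at most $C_1t\ell$.

There are at most $4\Lambda R+4$ terms. Let $B$ be the corresponding constant of Corollary 1.3, and choose $\ell_0(R)$ so that
$$B\le\min(C_1,c_0/2)\,\ell_0(R).$$
Partition the nonzero terms of equation (2) into minimal vanishing subsums, and consider the subsum containing $\beta_i(y)b^{i\ell}$.

Suppose first that it contains a boundary term. Comparing that term with $\beta_i(y)b^{i\ell}$ by Corollary 1.3, we get
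$$8C_1t\ell\le\Lambda t\ell\log b\le3C_1(k+2t)\ell+C_1\ell .$$
Hence $k\ge t/3$.

Suppose next that it contains no boundary term. By Lemma 3.1(1), it cannot consist only of blocks of $y$. So it contains a block of $x$, and Lemma 3.2 and Corollary 1.3 give
$$c_0t\ell\le3C_1k\ell+c_0\ell/2 .$$
Hence $k\ge c_0t/(6C_1)$. $\blacksquare$

### [3.ii] From nonzero digits to singular positions

For a positive integer $H$, put
$$Q_H=\{a/q:a\in\mathcal O,\ q\in\mathbb Z,\ 1\le q\le b^H\},\qquad\eta=b^{-2H-2}.$$
Multiplication by $b$ or by $\alpha$ maps $Q_H$ into itself. Distinct points of $Q_H$ are at least $b^{-2H}$ apart. The set of *singular positions* of $x\in\mathcal O$ is
$$Z_H(x)=\{p\in\mathbb Z:\operatorname{dist}(x/b^p,Q_H)>\eta\}.$$
For $A\subset\mathbb Z$, let $\nu_H(A)$ be the number of $H$-cells that meet $A$.

**Lemma 3.4.** *Let $x\in\mathcal O$.*

1. *If $Z_H(x)$ misses $[p-L,p]$, where $L\geq0$, then $\operatorname{dist}(x/b^p,Q_H)\le\eta b^{-L}$.*
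2. *If $t\ge0$ and $p\in Z_H(\alpha^tx)$, then $Z_H(x)$ meets $[p-\kappa t,p]$.*
3. *If $x\ne0$, then $Z_H(x)$ is finite and nonempty.*
4. *Suppose that $\Delta x=\sum_{j=1}^k\lambda_jb^{e_j}$, where $\Delta\in\mathbb Z$, $1\le|\Delta|\le b^H$, $\lambda_j\in\mathcal O$, $|\lambda_j|\le b^H$, and the $e_j$ are distinct integers. Then $\nu_H(Z_H(x))\le6k$.*

*Proof.* (1) For $p-L\le r\le p$, choose $a_r\in Q_H$ within $\eta$ of $x/b^r$. Then
$$|a_{r-1}-ba_r|\le(b+1)\eta<b^{-2H},$$
and so $a_{r-1}=ba_r$. Therefore $|x/b^p-a_p|=b^{-L}|x/b^{p-L}-a_{p-L}|\le\eta b^{-L}$.

(2) Otherwise, by (1), $x/b^p$ lies within $\eta b^{-\kappa t}$ of $Q_H$. Then $\alpha^tx/b^p$ lies within $\eta$ of $Q_H$, which is a contradiction.

(3) No $p\le0$ is singular. No large $p$ is singular, since $x/b^p\to0$. If there were no singular position, then (1) would give $x/b^p\in Q_H$ for all $p$. This is impossible because $Q_H$ is discrete.

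(4) Suppose that no $e_j$ satisfies $p-3H-3<e_j<p$. After division by $b^p$, the terms with $e_j\ge p$ belong to $\mathcal O$. The remaining terms have sum of norm at most $2b^Hb^{-3H-3}\le\eta$. Dividing by $\Delta$, we see that $p$ is not singular. So $Z_H(x)$ is covered by $k$ intervals, each containing $3H+2\le5H$ integers. Each of these meets at most six $H$-cells. $\blacksquare$

We now transfer Proposition 3.3 to singular positions. When $\ell$ is much larger than $H$, all the denominators in a window can be cleared at once.

**Proposition 3.5.** *Put $\Lambda'=\Lambda+2$ and $c_2=\min(1,c_1/3)$. For each $R\ge2$ there is a positive integer $\ell_1(R)$ such that, if*
$$H\ge1,\qquad\ell\ge\ell_1(R)H,\qquad1\le t\le R,\qquad x\in\mathcal O,\qquad y=\alpha^{t\ell}x,$$
*and $Z_H(y)$ meets $I_i$, then*
$$\chi_{J'}(Z_H(x))+\chi_{J'}(Z_H(y))\ge c_2t,\qquad\text{where } J'=[i-\Lambda't,\,i+\Lambda't].$$

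*Proof.* Call the left side $k$, and put $J=[i-(\Lambda+1)t,\,i+(\Lambda+1)t]$. Take
$$\ell_1(R)\ge\max\big(\ell_0(R),\ 8(\Lambda+1)R+4\big).$$

For $z\in\{x,y\}$, say that $j\in J$ is *clear for $z$* if $Z_H(z)$ misses $I_{j-1}\cup I_j\cup I_{j+1}$. In that case, Lemma 3.4(1) places $z/b^{(j+1)\ell}$ within $\eta b^{-2\ell}$ of a point with some denominator $q_{z,j}\le b^H$. Let $q$ be the product of all these denominators. By the choice of $\ell_1(R)$,
$$q\le b^{2H\,\#J}\le b^{\ell/2}.$$
If $j$ is clear for $z$, then
$$\|qz/b^{(j+1)\ell}\|\le q\eta b^{-2\ell}<\tfrac12b^{-\ell},$$
so $D(qz)$ misses $I_j$ by Lemma 3.1(3). Consequently
$$\chi_J(D(qx))+\chi_J(D(qy))\le3k.\tag{3}$$

Suppose first that $D(qy)$ meets $I_j$ for some $j\in[i-1,i+t]$. Apply Proposition 3.3 to $qx$ and $qy$ at this cell. The interval $[j-\Lambda t,j+\Lambda t]$ lies in $J$, so inequality (3) gives $3k\ge c_1t$.

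Suppose instead that $D(qy)$ misses $[(i-1)\ell,P)$, where $P=(i+t+1)\ell$. By Lemma 3.1(2), there is $a\in\mathcal O$ such that the points $a_r=b^{P-r}a/q$ satisfy
$$|y/b^r-a_r|\le\tfrac12b^{-\ell}\qquad(i\ell\le r\le P).\tag{4}$$
We show that $Z_H(y)$ meets each of $I_{i+1},\dots,I_{i+t}$, which gives $k\ge t$.

If it misses one of these cells, let $r$ be the last integer in that cell. By Lemma 3.4(1), some $a'\in Q_H$ is within $\eta b^{1-\ell}\le\frac12b^{-\ell}$ of $y/b^r$. Since $H<\ell/2$,
$$|a_r-a'|\le b^{-\ell}<\frac1{qb^H}.$$
Comparing denominators shows that $a_r=a'\in Q_H$. Hence $a_p\in Q_H$ for all $p\le r$. Since $\frac12b^{-\ell}\le\eta$, inequality (4) now shows that no point of $I_i$ is singular for $y$. This contradicts the hypothesis. $\blacksquare$

### [3.iii] From one scale to all scales

**Theorem 3.6.** *For each $\varepsilon>0$ there is $C_\varepsilon$ such that, for all nonzero $\gamma\in\mathcal O$ and all positive integers $H$ and $N$,*
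$$\sum_{n=1}^N\frac1{\nu_H(Z_H(\gamma\alpha^n))}\le C_\varepsilon HN^\varepsilon .$$

*Proof.* Fix $H$. Write $Z_n=Z_H(\gamma\alpha^n)$ and $\rho=2(\kappa+\Lambda')$. For a positive integer $L$, define
$$\Phi(L)=\sup\ \sum_{n=1}^L\frac1{\nu_H\big(Z_n\cap[p-\rho L,p+\rho L]\big)},$$
where the supremum is over all nonzero $\gamma\in\mathcal O$ and all $p\in Z_L$. By Lemma 3.4(2), each denominator is at least one. Thus $\Phi(L)\le L$.

**Claim.** There is $C_2$, independent of $R$ and $H$, such that
$$\Phi(R\ell)\le C_2(1+\log R)\,\Phi(\ell)$$
for all integers $R\ge2$ and $\ell\ge\ell_1(R)H$.

*Proof of Claim.* Put $L=R\ell$, and fix $\gamma$ and $p\in Z_L$. Let
$$W=[p-\rho L,\,p+\rho L],\qquad W'=[p-\rho L/2,\,p+\rho L/2].$$
For $1\le i\le R$, let $k_i$ be the number of $\ell$-cells that meet $Z_{i\ell}\cap W'$. By Lemma 3.4(2), there is a point
$$p_i\in Z_{i\ell}\cap[p-\kappa L,p].$$
In particular $k_i\ge1$.

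For $i<j$, apply Proposition 3.5 with $x=\gamma\alpha^{i\ell}$ and $t=j-i$, at the cell containing $p_j$. All the cells counted there lie within $(\Lambda't+1)\ell\le\Lambda'L$ of $p_j$, and hence inside $W'$. So
$$k_i+k_j\ge c_2(j-i).$$
Let $k_{(r)}$ be the $r$-th smallest of the $k_i$. Any $r$ distinct indices have diameter at least $r-1$, so $2k_{(r)}\ge c_2(r-1)$. Adding $k_{(r)}\ge c_2$ gives $3k_{(r)}\ge c_2r$. Therefore
$$\sum_{i=1}^R\frac1{k_i}\le\frac3{c_2}(1+\log R).\tag{5}$$

Now fix $i$. Taking every $(2\rho+2)$-th of the $k_i$ cells, we find $m\ge k_i/(2\rho+2)$ points $q_1,\dots,q_m$ of $Z_{i\ell}\cap W'$ with mutual distances greater than $(2\rho+1)\ell$. The windows
$$W_r=[q_r-\rho\ell,\,q_r+\rho\ell]$$
lie in $W$. They are more than $\ell\ge H$ apart, so no $H$-cell meets two of them.

For $(i-1)\ell<n\le i\ell$, each $W_r$ meets $Z_n$ by Lemma 3.4(2). The inequality between the arithmetic and harmonic means gives
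$$\frac1{\nu_H(Z_n\cap W)}\le\frac1{m^2}\sum_{r=1}^m\frac1{\nu_H(Z_n\cap W_r)} .$$
Sum over these $n$, and use the definition of $\Phi(\ell)$ with $\gamma\alpha^{(i-1)\ell}$ and $q_r$. We obtain
$$\sum_{(i-1)\ell<n\le i\ell}\frac1{\nu_H(Z_n\cap W)}\le\frac{\Phi(\ell)}m\le\frac{2\rho+2}{k_i}\,\Phi(\ell).$$
Summing over $i$ and using inequality (5) proves the Claim.

Choose $R$ so large that $C_2(1+\log R)\le R^\varepsilon$. Let $j\ge0$ be the least integer with $L=R^j\ell_1(R)H\ge N$. Then $R^j\le RN$, and $j$ applications of the Claim give
$$\Phi(L)\le R^{\varepsilon j}\ell_1(R)H\le\ell_1(R)R^\varepsilon HN^\varepsilon .$$
By Lemma 3.4(3), $Z_L$ is nonempty. So the sum in the theorem is at most $\Phi(L)$. $\blacksquare$

## 4. RECURRENCE SEQUENCES

### [4.i] From singular positions to terms of small weight

*Proof of Theorem 2.1.* Let $\alpha$ be a root of $f$ independent of $b$, and use the notation of Section 3. Put
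$$g(X)=f(X)/(X-\alpha)\in\mathcal O[X].$$
The sequence $g(\sigma)u$ is annihilated by $\sigma-\alpha$. Hence there is $\gamma\in\mathcal O$ with
$$(g(\sigma)u)_n=\gamma\alpha^n\qquad(n\ge0).$$
The sequences $u,\sigma u,\dots,\sigma^{d-1}u$ are linearly independent over $\mathbb Q$, and therefore over $K$. So $\gamma\ne0$.

We may assume that $N$ is a power of two. Let
$$T=\{1\le n\le N:w(u_n)\le s\}.$$
Repeatedly bisect $\{1,\dots,N\}$ into dyadic intervals. Call such an interval *crowded* if it contains more than $k_0$ points of $T$, where $k_0$ is given by Corollary 1.5.

**Claim.** For each length $G$, there are at most $CsN^\varepsilon$ crowded intervals of length $G$, where $C$ depends only on $f$, $b$ and $\varepsilon$.

*Proof of Claim.* In a crowded interval of length $G$, choose points $n_1<\dots<n_d$ of $T$ as in Corollary 1.5. Let $r_i\in\mathbb Z[X]$ be the remainder of $X^{n_i-n_1}$ modulo $f$. The coefficients of the $r_i$ are at most $e^{O(G)}$ in modulus, and they form a matrix with nonzero integer determinant $\Delta$. By Cramer's rule,
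$$\Delta g=\sum_{i=1}^d\mu_ir_i,\qquad\mu_i\in\mathcal O,\qquad|\Delta|,\ |\mu_i|\le e^{O(G)}.$$
The implied constants do not depend on $u$.

Apply this identity to $u$ at the index $n_1$, and multiply by a power of $\alpha$. We get
$$\Delta\gamma\alpha^n=\sum_{i=1}^d\mu_i\alpha^{n-n_1}u_{n_i}\qquad(n_1\le n<n_1+G).$$
Insert a representation of each $u_{n_i}$ with at most $s$ nonzero terms, and collect equal powers of $b$. The right side becomes a sum of at most $ds$ terms $\lambda_jb^{e_j}$, with distinct exponents and with $|\lambda_j|\le e^{O(G)}$.

So there is a positive integer $A=A(f,b)$ such that Lemma 3.4(4) applies with $H=AG$. It gives
$$\nu_H(Z_H(\gamma\alpha^n))\le6ds\qquad(n_1\le n<n_1+G).$$
Although $\Delta$ varies from one crowded interval to another, $\gamma$ and $H$ do not.

Each crowded interval of length $G$ supplies $G$ such indices $n\le2N$. Each index is supplied by at most two of these intervals. If there are $M$ of them, Theorem 3.6 yields
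$$\frac{MG}{6ds}\le2\sum_{n=1}^{2N}\frac1{\nu_H(Z_H(\gamma\alpha^n))}\le2C_\varepsilon AG(2N)^\varepsilon .$$
Cancelling $G$ proves the Claim.

Singletons are not crowded, so the maximal uncrowded dyadic intervals partition $\{1,\dots,N\}$. Each of them is either the whole range or one half of a crowded interval. Each contains at most $k_0$ points of $T$. Hence
$$\#T\le k_0+2k_0(1+\log_2N)\,CsN^\varepsilon .$$
Since $\varepsilon>0$ is arbitrary, the theorem follows. $\blacksquare$

### [4.ii] A characterization and some examples

**Theorem 4.1.** *For a non-degenerate sequence $u$, the following are equivalent:*

1. *$u$ has a root independent of $b$;*
2. *$u$ has (A);*
3. *$u$ has (B);*
4. *$u$ has (C).*

*Proof.* The sequences $mu$ all have the same minimal polynomial. So (1) implies (2) by Theorem 2.1. We saw in Section 2 that (2) implies (3) and that (3) implies (4).

Suppose that (1) fails. Then each root $\alpha$ satisfies $\alpha^k=b^j$ for some $k\ge1$ and $j\ge0$. The conjugates of $\alpha$ are also roots of $u$, and they have the same $k$-th power. Non-degeneracy therefore forces $\alpha\in\mathbb Z$. It follows that
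$$u_n=\sum_\alpha P_\alpha(n)\alpha^n,\qquad P_\alpha\in\mathbb Q[X],$$
where each $\alpha^n$ is a bounded integer times a power of $b$.

Choose $h\ge1$ and $e\ge0$ so that $b^e(b^h-1)$ clears the denominators of all the $P_\alpha$. Then $b^e(b^h-1)u_n$ is a sum of $O(\log n)$ signed powers of $b$. By Proposition 1.1(2), $v_h(u_n)=O(\log n)$. So (4) fails. $\blacksquare$

The proof shows that an irrational root of a non-degenerate sequence is independent of every base. Taking $s=N^{1-\varepsilon}$ in Theorem 2.1 gives the next two results.

**Corollary 4.2.** *Let $u$ be non-degenerate, with a root that is irrational or, more generally, independent of $b$. Let $0<\varepsilon<1$. For all but at most $N^{1-\varepsilon+o(1)}$ of the integers $n\le N$, the term $u_n$ has at least $n^{1-\varepsilon}$ nonzero digits in base $b$. Consequently*
$$\frac{\log S(u_n)}{\log n}\longrightarrow1$$
*along a set of density one, and $\sum_{n\le N}S(u_n)=N^{2+o(1)}$.*

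**Corollary 4.3.** *In every base, the $n$-th Fibonacci number has $n^{1+o(1)}$ nonzero digits for almost all $n$. The same holds for the Lucas and Pell numbers.*

*Remarks.* 1. The independent root need not be the largest root. For an ordinary elliptic curve $E$ over $\mathbb F_2$, we have
$$\#E(\mathbb F_{2^n})=2^n+1-\alpha^n-\bar\alpha^n,$$
where $|\alpha|=\sqrt2$ and $\alpha/\bar\alpha$ is not a root of unity. Corollary 4.2 applies to the binary expansion of this number, even though the dominant root equals the base.

2. Shifting $u$ does not change its minimal polynomial. So Theorem 2.1 holds, with the same constant, on every interval of $N$ consecutive indices.

3. The example $2^n+(-2)^n$ shows that non-degeneracy cannot be omitted. For an arbitrary $u$, however, there is $M$ such that each subsequence $\{u_{Mn+r}\}_n$ is either zero or non-degenerate. Theorem 4.1 then decides each residue class separately.

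4. The constant in Theorem 2.1 is ineffective, because it depends on the heights of the exceptional points in Fact 1.2. The exponent $\varepsilon$ comes from the factor $C_2(1+\log R)$ lost at each scale in Theorem 3.6. Our argument therefore leaves the following open.

**Question 4.4.** Under the hypotheses of Theorem 2.1, is there $c>0$ such that $w(u_n)\ge cn$ for almost all $n$?
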